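\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Transience on groups at low disorder]{Transience of random walks on groups at low disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every transient Cayley graph, a random walk in a uniformly elliptic i.i.d.\ environment of sufficiently low disorder is transient, and that the environment seen from the walk has an invariant measure equivalent to the product law. No symmetry, reversibility or drift condition is imposed. This answers at low disorder, for all finitely generated groups, a question raised for $\Z^d$ by Kalikow in \cite{K81} and settled for Dirichlet environments by Sabot in \cite{Sa11}.
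\end{abstract}

\maketitle

\section{Introduction and Main Results}

Deciding whether a non-reversible random walk in a random environment is transient is one of the oldest problems about this model. Kalikow asked in \cite[Problem 3]{K81} whether every elliptic i.i.d.\ environment on $\Z^d$, $d\ge3$, is transient. The question makes sense on any finitely generated group, where the natural answer is suggested by the theorem of Varopoulos: the simple random walk is transient exactly when the volume growth is at least cubic. In \cite{Sa11}, Sabot confirmed this answer on every Cayley graph for Dirichlet environments, through an identity which is particular to these laws. In this article we confirm it on every Cayley graph for arbitrary laws of low disorder.

Let $\Gamma$ be a group with identity $o$ and a finite symmetric generating set $S$. We write $|x|$ for the word length and set $B_n:=\{x:|x|\le n\}$. An \emph{environment} is a family $\omega=(\omega(x))_{x\in\Gamma}$ of probability vectors $\omega(x)=(\omega(x,s))_{s\in S}$. It defines a Markov chain $(X_n)_{n\ge0}$ on $\Gamma$ with kernel
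$$
P_\omega(x,xs):=\omega(x,s),
$$
whose law when started from $x$ is denoted by $P_{x,\omega}$. We take the vectors $\omega(x)$ to be i.i.d.\ under a probability $\P$, with expectation $\E$, and call $(X_n)$ a \emph{random walk in a random environment} (RWRE). The group acts on environments by $(\tau_x\omega)(y):=\omega(xy)$, and the Markov chain $(\tau_{X_n}\omega)_{n\ge0}$ is the \emph{environment seen from the walk}. Our only hypothesis on $\P$ is the following.

\medskip
\noindent\textbf{Low disorder condition} (D). Given $\kappa,\epsilon\in(0,1]$, we say that (D)$_{\kappa,\epsilon}$ holds if the support $\Sigma$ of the law of $\omega(o)$ satisfies
$$
p(s)\ge\kappa\quad\text{and}\quad|p(s)-p'(s)|\le\epsilon\qquad\text{for all }p,p'\in\Sigma\text{ and }s\in S.
$$

The law of $\omega(o)$ may be discrete, and its mean need not be symmetric. Our first result concerns transience.

\begin{theorem}\label{thm:trans}
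Suppose that the simple random walk on $(\Gamma,S)$ is transient. For every $\kappa>0$ there are $\epsilon_0>0$ and $C<\infty$, depending only on $\Gamma$, $S$ and $\kappa$, such that (D)$_{\kappa,\epsilon_0}$ implies
$$
\E\sum_{n\ge0}P_\omega^n(o,o)\le C .
$$
In particular, the RWRE is transient for $\P$-almost every $\omega$.
\end{theorem}

The hypothesis on $\Gamma$ is necessary, because the simple random walk itself satisfies (D)$_{1/|S|,\epsilon}$ for every $\epsilon$. Our second result concerns the environment seen from the walk.

\begin{theorem}\label{thm:inv}
Under the assumptions of Theorem \ref{thm:trans}, the environment seen from the walk has an invariant probability measure $\mathbb Q=\varphi\,\P$ with $\varphi>0$ and
$$
\E\big[\varphi^{3/2}+\varphi^{-1}\big]\le C .
$$
If $\Gamma$ has polynomial growth, then for every $q<\infty$ one also has $\E[\varphi^q+\varphi^{-q}]<\infty$, provided that $\epsilon_0$ is small enough depending on $q$.
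\end{theorem}

Standard ergodic arguments then give the following corollary.

\begin{cor}\label{cor:main}
Under the assumptions of Theorem \ref{thm:trans}:
\begin{enumerate}
\item[i.] $\mathbb Q$ is ergodic, and it is the only invariant probability which is absolutely continuous with respect to $\P$.
\item[ii.] $|X_n|/n$ converges almost surely to a deterministic constant.
\item[iii.] If $\Gamma$ has subexponential growth, then for $\P$-almost every $\omega$ all bounded $P_\omega$-harmonic functions are constant.
\end{enumerate}
\end{cor}

Let us place these results among earlier ones. On $\Z^d$, $d\ge3$, small perturbations of the simple random walk have been analyzed by multiscale methods under an isotropy assumption \cite{BK91,SZ06,BZ07}. Baur and Bolthausen \cite{BB15} weakened this assumption, for transience, to invariance under the coordinate reflections. Transience also holds for balanced environments \cite{GZ12}, and under conditions which force a drift \cite{K81,Sz03,Sa04}. Directional transience has recently been shown to imply ballisticity \cite{O26}, but this says nothing about walks which have no direction of escape. Invariant densities are known for balanced \cite{L82}, Dirichlet \cite{Sa13} and certain ballistic \cite{BCR16} environments. On other groups, besides \cite{Sa11}, there is a proof of transience on regular trees \cite{ABD14}, and there are stationary measures in reversible settings \cite{LS99}. We know of no earlier transience result for general laws of low disorder on the Heisenberg group or on a group of intermediate growth.

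The multiscale proofs compare the walk with a Brownian motion whose drift vanishes by symmetry, and no such limit is available on a general group. Nor is the smallness of $\epsilon$ enough without the independence. On a group of subexponential growth, the conductances $e^{-\epsilon\min(|x|,|y|)}$ give a positive recurrent chain within $O(\epsilon)$ of the simple random walk, and an i.i.d.\ environment may imitate it on arbitrarily large balls. We stress that our results are perturbative: Kalikow's question at arbitrary disorder is not resolved here.

The proofs use nothing about $\Gamma$ beyond its volume growth. We kill the walk at rate $1-\theta$, consider the density $\pi$ of a cloud of such walks fed uniformly at the same rate, and show that a bound on positive and negative moments of $\pi$ implies a better one. Continuity in $\theta$ then makes the bound uniform. The improvement comes from Talagrand's convex distance inequality \cite{T95}, in two different ways. When the growth is polynomial, we average environments with weights given by $\pi$, in the manner of Kalikow \cite{K81} and of its killed version in \cite{Sa04}. This averaging preserves pointwise bounds on $\pi$, so that a typical environment is close in a weighted $\ell^2$ norm to one in which $\pi$ is well behaved everywhere. When the growth is faster, pointwise bounds are no longer available. We then derive lower tail estimates for sums over paths, as is done for directed polymers in \cite{CH02,M10}, and control the upper tail of $\pi$ by decomposing the cloud according to where it first meets a given trajectory.

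Section \ref{sec:prelim} fixes the notation and collects the tools. Section \ref{sec:poly} treats groups of polynomial growth and Section \ref{sec:fast} treats the remaining ones. In Section \ref{sec:end} we remove the killing and deduce the three results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
We write $x\sim y$ if $y\in xS$, and sums over $x\sim y$ run over ordered pairs. We set $\nabla f=\nabla f(x,y):=f(y)-f(x)$ and $\jb{x}:=1+|x|$. The norm of $\ell^p$ is $\|\cdot\|_p$ and that of $L^p(\P)$ is $\|\cdot\|_{L^p}$. Constants $c,C$ may change from line to line. They depend on $\Gamma$, $S$, $\kappa$ and on the parameters indicated in each statement, but never on $\epsilon$, $\P$ or the parameter $\theta$ introduced below.

Condition (D)$_{\kappa,\epsilon}$ is assumed from now on. We regard $\P$ as a measure on the compact space $\Omega:=\Sigma^\Gamma$, and denote by $\Omega_\kappa\supseteq\Omega$ the set of all environments with entries at least $\kappa$. For two environments we put
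$$
\Delta(\omega,\omega'):=\{z\in\Gamma:\omega(z)\ne\omega'(z)\}.
$$
A random field $\xi$ is \emph{stationary} if $\xi(x,\omega)=\xi(o,\tau_x\omega)$. If $F\ge0$ satisfies $F(x,y,\omega)=F(o,x^{-1}y,\tau_x\omega)$, then $\E F(x,o)=\E F(o,x^{-1})$, and we get the \emph{mass transport} identity
\begin{equation}\label{eq:mtp}
\E\sum_yF(o,y)=\E\sum_xF(x,o).
\end{equation}

\subsection{Volume growth}
We use three classical facts.
\begin{enumerate}
\item[G1.] The simple random walk is transient if and only if $|B_n|\ge cn^3$ for all $n$ (Varopoulos, see \cite{VSC92}).
\item[G2.] For each $D$, either $|B_n|\ge cn^D$ for all $n$, or $\Gamma$ has polynomial growth. This is Gromov's theorem \cite{Gr81} in the form given in \cite{DW84}.
\item[G3.] If $D>2$ and $|B_n|\ge cn^D$ for all $n$, then for all finitely supported $f$
$$
\|f\|_{D/(D-1)}\le C\|\nabla f\|_1\qquad\text{and}\qquad\|f\|_{2D/(D-2)}\le C\|\nabla f\|_2,
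$$
see \cite{VSC92,CS93}. Passing to $(|f|-t)^+$ and letting $t\downarrow0$ extends these Sobolev inequalities to all $f$ tending to $0$ at infinity.
\end{enumerate}

\subsection{Green's functions of the killed walk}
For $\theta\in[\frac12,1)$ and $\omega\in\Omega_\kappa$ define
$$
Q:=\theta P_\omega,\qquad G:=\sum_{n\ge0}Q^n,\qquad U(y):=G(y,y),\qquad \pi(y):=(1-\theta)\sum_xG(x,y).
$$
We add a subscript $\omega$ when several environments are in play. A path $\sigma=(\sigma_0,\dots,\sigma_n)$ has weight $w_\omega(\sigma):=\prod_{i=1}^nQ(\sigma_{i-1},\sigma_i)$. Under the law $P^\theta_{x,\omega}$ of the \emph{killed walk}, the whole trajectory equals a given path $\sigma$ starting at $x$ with probability $(1-\theta)w_\omega(\sigma)$. Likewise, $\pi(y)$ is $1-\theta$ times the total weight of the paths ending at $y$. We have
\begin{equation}\label{eq:basic}
\sum_yG(x,y)=\frac1{1-\theta},\qquad G(x,y)\le U(y),\qquad\pi=(1-\theta)+\pi Q .
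\end{equation}
By \eqref{eq:mtp}, $\E\pi(o)=1$, so $\pi$ is almost surely finite. Since $Q(x,x')\ge\kappa/2$ for neighbors,
\begin{equation}\label{eq:harnack}
G(x,y)\ge\tfrac\kappa2G(x',y),\qquad G(y,x)\ge\tfrac\kappa2G(y,x'),\qquad\pi(x)\ge\tfrac\kappa2\pi(x')\qquad\text{for }x\sim x'.
\end{equation}

All our Green's function estimates come from the next inequality. For a convex function $\Psi$ let $D_\Psi(t,t'):=\Psi(t')-\Psi(t)-\Psi'(t)(t'-t)\ge0$.

\begin{lemma}\label{lem:energy}
Let $R,\hat R$ be nonnegative kernels on $\Gamma$ with the same row sums $\vartheta(x)\le1$, and let $m>0$ satisfy $m\hat R\le m$. Let $u\ge0$ be bounded, with $u=\mathbf 1_{\{o\}}+Ru$ and $\sum_xm(x)u(x)<\infty$. If $\Psi$ is convex and $C^1$ on $[0,\sup u]$, with $\Psi(0)=\Psi'(0)=0$, then
$$
\sum_{x,y}m(x)\hat R(x,y)D_\Psi(u(x),u(y))\le m(o)\Psi'(u(o))+\sum_{x,y}m(x)\Psi'(u(x))(R-\hat R)(x,y)\nabla u .
$$
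\end{lemma}

\begin{proof}
All sums converge absolutely, because $\Psi'$ is bounded, $Ru\le u$ and $m\hat R\le m$. The last of these also shows that the left-hand side is at most
$$
\sum_xm(x)\Big[(1-\vartheta(x))\Psi(u(x))-\Psi'(u(x))\sum_y\hat R(x,y)\nabla u\Big].
$$
Now insert $\sum_yR(x,y)\nabla u=(1-\vartheta(x))u(x)-\mathbf 1_{\{o\}}(x)$ and use $\Psi(t)\le t\Psi'(t)$.
\end{proof}

For $\Psi(t)=t^a$ with $a>1$ we will use that $D_\Psi(t,t')\ge c\,t^{a-2}(t'-t)^2$ when $t'/t$ stays in a fixed compact subset of $(0,\infty)$.

\subsection{The convex distance}
Talagrand's inequality \cite[Theorem 4.1.1]{T95} states the following. On a finite product of probability spaces, let $d(\omega)$ be the Euclidean distance from the origin to the convex hull of the vectors $(\mathbf 1\{\omega'_i\ne\omega_i\})_i$, where $\omega'$ ranges over a set $\cA$. Then $\E e^{d^2/4}\le1/\P(\cA)$. We need it for countable products.

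\begin{lemma}\label{lem:tal}
Let $\cA\subseteq\Omega$ be a Borel set with $\P(\cA)>0$. There is a measurable $d_\cA:\Omega\to[0,\infty]$ with $\E e^{d_\cA^2/4}\le2/\P(\cA)$ such that each $\omega\in\Omega$ admits a probability $\nu$ on $\cA$ with
\begin{equation}\label{eq:nu}
\sum_z\nu\{\omega':\omega'(z)\ne\omega(z)\}^2\le d_\cA(\omega)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose a compact $\cA'\subseteq\cA$ with $\P(\cA')\ge\P(\cA)/2$ and enumerate $\Gamma$. Let $d_n$ be the convex distance to $\cA'$ computed from the first $n$ coordinates. It is nondecreasing in $n$, and $d_\cA:=\sup_nd_n$ satisfies the moment bound by monotone convergence. For each $n$ there is a probability $\nu_n$ on $\cA'$ for which the first $n$ terms in \eqref{eq:nu} add up to $d_n(\omega)^2$. The sets $\{\omega'(z)\ne\omega(z)\}$ are open, so any weak limit point of $(\nu_n)$ satisfies \eqref{eq:nu}.
\end{proof}

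\begin{cor}\label{cor:tal}
Let $\cA,\cB\subseteq\Omega$ be Borel sets and $t,K>0$. Suppose that for each $\omega'\in\cA$ there is a function $\ell:\Gamma\to[0,\infty)$ with $\|\ell\|_2\le K$ and $\sum_{z\in\Delta(\omega,\omega')}\ell(z)\ge t$ for all $\omega\in\cB$. Then $\P(\cA)\P(\cB)\le2e^{-t^2/4K^2}$.
\end{cor}

\begin{proof}
Assume $\P(\cB)>0$. For $\omega'\in\cA$, integrate the hypothesis against the measure on $\cB$ given by Lemma \ref{lem:tal}. The Cauchy--Schwarz inequality gives $d_\cB(\omega')\ge t/K$, and Markov's inequality concludes.
\end{proof}

\section{Proof of Theorems \ref{thm:trans} and \ref{thm:inv} (Part I): polynomial growth}\label{sec:poly}

In this section we assume that $cn^3\le|B_n|\le Cn^D$ for some $D$ and all $n\ge1$, and we prove the following estimate.

\begin{proposition}\label{prop:poly}
For every $q\ge100(D+2)$ there are $\epsilon_1(q)>0$ and $C(q)$ such that, if $\epsilon\le\epsilon_1(q)$, then
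$$
\E\big[\pi(o)^q+\pi(o)^{-q}+U(o)\big]\le C(q)\qquad\text{for all }\theta\in[\tfrac12,1).
$$
\end{proposition}

Set $\gamma:=1/100$, and call a function $m$ on $\Gamma$ \emph{$K$-tame} if
$$
K^{-1}\jb x^{-\gamma}\le m(x)\le K\jb x^{\gamma}\qquad\text{for all }x .
$$
We first show that $\pi(o)$ is stable under $\ell^2$ perturbations of an environment in which $\pi$ is tame. We then show that a typical environment is such a perturbation.

\subsection{Decay from a weighted energy}
Call $f:\Gamma\to(0,\infty)$ \emph{anchored} if it tends to $0$ at infinity and every nonempty set $\{f\ge t\}$ with $t>0$ is connected and contains $o$. The function $u=G(\cdot,o)$ is anchored. Indeed, $u(x)\le\theta^{|x|}/(1-\theta)$, and a finite component of $\{u\ge t\}$ avoiding $o$ would contain a local maximum of $u$, where $u=Qu$ is impossible. The next lemma is in the spirit of Thomassen's transience criterion \cite{Th92}.

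\begin{lemma}\label{lem:decay}
If $f$ is anchored, then for all $z\in\Gamma$
$$
f(z)^2\le C\jb z^{-1/4}\sum_{x\sim y}\jb x^{-\gamma}|\nabla f|^2 .
$$
\end{lemma}

\begin{proof}
Denote the sum by $\cE$. Let $t_k$ be the $2^k$-th largest value of $f$, counted with multiplicity, so that $t_k\downarrow0$. The set $A_k:=\{f>t_k\}$ has fewer than $2^k$ points, and it is either empty or connected and contains $o$. Hence $|x|\le2^k-2$ on $A_k$.

The function $f_k:=(\min(f,t_k)-t_{k+1})^+$ vanishes off $A_{k+1}$, equals $t_k-t_{k+1}$ at $2^k$ points or more, and satisfies $|\nabla f_k|\le|\nabla f|$. By G3 with exponent $3$,
$$
2^{k/3}(t_k-t_{k+1})^2\le\|f_k\|_6^2\le C2^{\gamma k}\cE .
$$
Since $\frac13-\gamma\ge\frac14$, summation gives $t_k\le C2^{-k/8}\cE^{1/2}$. Finally, if $2^k\le\jb z<2^{k+1}$ then $z\notin A_k$, so that $f(z)\le t_k$.
\end{proof}

\subsection{A deterministic stability estimate}

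\begin{proposition}\label{prop:stab}
Let $\omega,\hat\omega\in\Omega_\kappa$, and suppose that $m:=\pi_{\hat\omega}$ is $K$-tame. Put
$$
b(x):=\max_{s\in S}|\omega(x,s)-\hat\omega(x,s)|,\qquad\beta^2:=\sum_x\jb x^{-4\gamma}b(x)^2 .
$$
Then $\big|\log\big(\pi_\omega(o)/m(o)\big)\big|\le C(K)(\beta+\beta^2)$.
\end{proposition}

\begin{proof}
We may assume $\beta<\infty$. Constants in this proof depend on $K$. Write $Q,\hat Q$ for the two killed kernels, $u:=G_\omega(\cdot,o)$ and $\hat u:=G_{\hat\omega}(\cdot,o)$. Both functions decay exponentially while $m$ and $|B_n|$ grow polynomially, so all the sums below are finite and Lemma \ref{lem:energy} applies with $R=Q$ and $\hat R=\hat Q$. Note that for any $F\ge0$
\begin{equation}\label{eq:bsum}
\sum_xm(x)b(x)^2F(x)\le K\beta^2\sup_x\jb x^{1/20}F(x).
\end{equation}

\emph{Step 1: decay of $u$.} We use a logarithmic test function, as in the proof of the weak maximum principle for operators with drift \cite[Chapter 8]{GT01}. Let
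$$
W:=1+u(o),\qquad v:=W-u\ge1,\qquad f:=\log(W/v),\qquad h:=u/W .
$$
Then $f$ is anchored and $h\le\min(1,f)$. Moreover $Qv=\theta W-u+\mathbf 1_{\{o\}}\le2v$, so the ratio $\rho:=v(y)/v(x)$ lies in $[\kappa/4,4/\kappa]$ for $x\sim y$. For $\Psi(t):=\log\frac W{W-t}-\frac tW$ we have $\Psi'(u(o))\le1$ and
$$
D_\Psi(u(x),u(y))=\rho-1-\log\rho\ge c|\nabla f|^2,\qquad\Psi'(u(x))|\nabla u|=h(x)|\rho-1|\le Ch(x)|\nabla f| .
$$
Thus Lemma \ref{lem:energy} bounds $\cE:=\sum_{x\sim y}m(x)|\nabla f|^2$ by $C+C\sum_{x\sim y}m(x)b(x)h(x)|\nabla f|$. By Young's inequality and \eqref{eq:bsum},
$$
\cE\le C+C\beta^2\sup_x\jb x^{1/20}h(x)^2 .
$$
Lemma \ref{lem:decay} gives $f(x)^2\le C\jb x^{-1/4}\cE$. Since $h^2\le(h^2)^{1/5}\le(f^2)^{1/5}$, the supremum is at most $C\cE^{1/5}$, and therefore $\cE\le C(1+\beta^{5/2})$. It follows that $\log W=f(o)\le C(1+\beta^2)$ and
\begin{equation}\label{eq:udecay}
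u(x)\le Wf(x)\le Ce^{C\beta^2}\jb x^{-1/8}.
\end{equation}

\emph{Step 2: the gradient of $u$.} Take now $\Psi(t)=t^{3/2}$ in Lemma \ref{lem:energy}. Using \eqref{eq:harnack}, Young's inequality, \eqref{eq:bsum} and \eqref{eq:udecay}, we get
\begin{equation}\label{eq:ugrad}
\sum_{x\sim y}m(x)u(x)^{-1/2}|\nabla u|^2\le Cu(o)^{1/2}+C\sum_xm(x)b(x)^2u(x)^{3/2}\le Ce^{C\beta^2}.
\end{equation}
As $\frac1{20}\le\frac1{16}$, we also have $\sum_xm(x)b(x)^2u(x)^{1/2}\le C\beta^2e^{C\beta^2}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:b1}
\sum_{x\sim y}m(x)b(x)|\nabla u|\le C\beta e^{C\beta^2}.
\end{equation}
Applied to the pair $(\hat\omega,\hat\omega)$, estimates \eqref{eq:udecay} and \eqref{eq:ugrad} hold for $\hat u$ without the exponential factors. The same argument, with the original $b$, then yields
\begin{equation}\label{eq:b2}
\sum_{x\sim y}m(x)b(x)|\nabla\hat u|\le C\beta,\qquad\sum_xm(x)b(x)^2\hat u(x)\le C\beta^2 .
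\end{equation}

\emph{Step 3: the upper bound.} Since $m-m\hat Q=1-\theta$ and $u-Qu=\mathbf 1_{\{o\}}$,
$$
\pi_\omega(o)=\sum_x(m-m\hat Q)(x)u(x)=m(o)+\sum_{x\sim y}m(x)(Q-\hat Q)(x,y)\nabla u .
$$
By \eqref{eq:b1} and $m(o)\ge1/K$, this is at most $m(o)(1+C\beta e^{C\beta^2})\le m(o)e^{C(\beta+\beta^2)}$.

\emph{Step 4: the lower bound.} Choose a path ending at $o$ with probability proportional to $w_{\hat\omega}$. The mean of $w_\omega/w_{\hat\omega}$ is $\pi_\omega(o)/m(o)$, and the mean number of steps from $x$ to $y$ is $m(x)\hat Q(x,y)\hat u(y)/m(o)$. By Jensen's inequality,
$$
\log\frac{\pi_\omega(o)}{m(o)}\ge\frac1{m(o)}\sum_{x\sim y}m(x)\hat u(y)\hat Q(x,y)\log\frac{Q(x,y)}{\hat Q(x,y)} .
$$
Ellipticity gives $\hat Q\log(Q/\hat Q)\ge Q-\hat Q-Cb(x)^2$. The rows of $Q-\hat Q$ add up to zero, so in the linear term $\hat u(y)$ may be replaced by $\nabla\hat u$. By \eqref{eq:harnack} and \eqref{eq:b2}, the right-hand side is at least $-C(\beta+\beta^2)$.
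\end{proof}

\subsection{Kalikow's average of tame environments}

\begin{lemma}\label{lem:kal}
Let $\cA\subseteq\Omega$ be a Borel set of positive probability on which $\pi$ is $K$-tame. For each $\omega\in\Omega$ there is a number $\bar m$ between $\inf_\cA\pi(o)$ and $\sup_\cA\pi(o)$ such that
$$
\big|\log(\pi_\omega(o)/\bar m)\big|\le C(K)\,\epsilon\,\big(1+d_\cA(\omega)^2\big).
$$
\end{lemma}

\begin{proof}
Let $\nu$ be given by Lemma \ref{lem:tal}, and define
$$
m(x):=\int\pi_{\omega'}(x)\,\nu(d\omega'),\qquad\hat\omega(x,s):=\frac1{m(x)}\int\pi_{\omega'}(x)\,\omega'(x,s)\,\nu(d\omega').
$$
Then $\hat\omega\in\Omega_\kappa$ and $m$ is $K$-tame. Integrating the last identity of \eqref{eq:basic} gives $m=(1-\theta)+mQ_{\hat\omega}$. We iterate this equation and note that $mQ_{\hat\omega}^n(y)\le\theta^n\sum_{x\in yB_n}m(x)\to0$. This shows that $m=\pi_{\hat\omega}$.

By condition (D) and tameness,
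$$
|\hat\omega(x,s)-\omega(x,s)|\le\epsilon K^2\jb x^{2\gamma}\,\nu\{\omega':\omega'(x)\ne\omega(x)\}.
$$
Hence $\beta\le\epsilon K^2d_\cA(\omega)$ in Proposition \ref{prop:stab}, and we may take $\bar m=m(o)$.
\end{proof}

\subsection{Finishing the proof of Proposition \ref{prop:poly}}
Let $\Phi(\theta):=\E[\pi(o)^q+\pi(o)^{-q}]$. We have $1-\theta\le\pi(o)\le\sum_n\theta^n|B_n|$. Therefore $\Phi$ is continuous on $[\frac12,1)$, and we can fix $M=M(q)>2^{q+2}$, independent of $\P$, with $\Phi(\frac12)<M$. We claim that if $\epsilon$ is small enough, depending on $q$ but not on $\theta$, then
\begin{equation}\label{eq:boot1}
\Phi(\theta)\le M\quad\Longrightarrow\quad\Phi(\theta)\le2^{q+2}.
\end{equation}

Suppose that $\Phi(\theta)\le M$, and let $\mathcal K(\omega)$ be the least $K$ for which $\pi_\omega$ is $K$-tame. Since $\gamma q\ge D+2$,
\begin{equation}\label{eq:K}
\E\mathcal K^q\le M\sum_x\jb x^{-\gamma q}\le CM .
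\end{equation}
Choose $K=K(q)$ with $\P(\mathcal K>K)\le1/(8M)$. As $\E\pi(o)=1$ and $\E\pi(o)^2\le M$, the Markov and Paley--Zygmund inequalities give $\P(\pi(o)\le2)\ge\frac12$ and $\P(\pi(o)\ge\frac12)\ge1/(4M)$. So each of the sets
$$
\cA_+:=\{\mathcal K\le K,\ \pi(o)\le2\},\qquad\cA_-:=\{\mathcal K\le K,\ \pi(o)\ge\tfrac12\}
$$
has probability at least $1/(8M)$. Lemma \ref{lem:kal} gives $\pi(o)^{\pm1}\le2\exp\{C\epsilon(1+d_{\cA_\pm}^2)\}$. If $4Cq\epsilon\le1$, then Jensen's inequality and Lemma \ref{lem:tal} yield
$$
\E\pi(o)^{\pm q}\le2^qe^{Cq\epsilon}(16M)^{4Cq\epsilon}.
$$
This is at most $2^{q+1}$ for small $\epsilon$, which proves \eqref{eq:boot1}. Consequently $\Phi$ never takes the value $M$, and by continuity $\Phi<M$ on $[\frac12,1)$.

It remains to bound $U(o)$. Lemma \ref{lem:energy} with $R=\hat R=Q$, $m=\pi$, $u=G(\cdot,o)$ and $\Psi(t)=t^2$ gives $\sum_{x\sim y}\pi(x)|\nabla u|^2\le C\pi(o)U(o)$. Lemma \ref{lem:decay} at $z=o$ then shows that $U(o)\le C\mathcal K\pi(o)\le C\mathcal K^2$, and \eqref{eq:K} completes the proof.\qed

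\section{Proof of Theorems \ref{thm:trans} and \ref{thm:inv} (Part II): fast growth}\label{sec:fast}

We now assume that $|B_n|\ge cn^D$ for all $n$ with $D:=3000$, and make no assumption in the other direction. The numerical values in this section have not been optimized. Our goal is the following counterpart of Proposition \ref{prop:poly}.

\begin{proposition}\label{prop:fast}
There are $\epsilon_2>0$ and $C$ such that, if $\epsilon\le\epsilon_2$, then
$$
\E\big[\pi(o)^{3/2}+\pi(o)^{-5}+U(o)\big]\le C\qquad\text{for all }\theta\in[\tfrac12,1).
$$
\end{proposition}

We will study the consequences of the hypothesis
\begin{equation}\label{eq:H}
\Phi(\theta):=\E\big[\pi(o)^{3/2}+\pi(o)^{-5}\big]\le M .
\end{equation}
In every statement which assumes \eqref{eq:H}, the constants may depend on $M$. Set
$$
\delta:=\frac1{1200},\qquad r:=1+\delta,\qquad a:=r\Big(1-\frac2D\Big),
$$
and observe that $a>1$.

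\subsection{Summability of the Green's function}
Define
$$
g(x,y):=\frac{G(x,y)}{\pi(y)},\qquad V^+:=\sum_yg(o,y)^r,\qquad V^-:=\sum_xg(x,o)^r .
$$

\begin{lemma}\label{lem:V}
If \eqref{eq:H} holds, then $\|V^\pm\|_{L^4}\le C$. Moreover,
\begin{equation}\label{eq:Gr}
\E\sum_zG(o,z)^r\le C\qquad\text{and}\qquad\E\sum_z\big(\pi(z)g(z,o)\big)^r\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be either $g(\cdot,o)$ or $g(o,\cdot)$, and let $V:=\sum_xf(x)^r$. By \eqref{eq:basic} we have $\sum_xf(x)\le(1-\theta)^{-2}$, so $V$ is a bounded random variable. By \eqref{eq:harnack}, the values of $f$ at neighboring sites are comparable. We claim that almost surely
\begin{equation}\label{eq:fenergy}
\sum_{x\sim y}\pi(x)f(x)^{a-2}|\nabla f|^2\le Cf(o)^{a-1}.
\end{equation}
This is Lemma \ref{lem:energy} with $m=\pi$, $u=\pi(o)f$, $\Psi(t)=t^a$ and the following choice of $R=\hat R$. If $f=g(\cdot,o)$ we take $R=Q$. Here $\sum_x\pi(x)u(x)$ is finite, since by \eqref{eq:mtp} its mean is $1/(1-\theta)$. If $f=g(o,\cdot)$ we take the reversed kernel $R(x,y)=\pi(y)Q(y,x)/\pi(x)$. It is substochastic, at least $c$ between neighbors, and satisfies $\pi R=\theta\pi$ and $u=\mathbf 1_{\{o\}}+Ru$. Here $\sum_x\pi(x)u(x)=\pi(o)/(1-\theta)$.

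Let $\alpha:=r(D-1)/D$, so that $2\alpha-a=r$. We apply the first inequality of G3 to $f^\alpha$, followed by Cauchy--Schwarz and \eqref{eq:fenergy}:
$$
V^{2-2/D}\le C\Big(\sum_{x\sim y}f(x)^{\alpha-1}|\nabla f|\Big)^2\le Cf(o)^{a-1}\sum_x\frac{f(x)^r}{\pi(x)} .
$$
Now $f(o)\le V^{1/r}$. By H\"older's inequality with $k:=3r$, the last sum is at most $V^{1-1/k}\big(\sum_xf(x)^r\pi(x)^{-k}\big)^{1/k}$. Since
$$
\Big(2-\frac2D\Big)-\frac{a-1}r-\Big(1-\frac1k\Big)=\frac1r+\frac1k=\frac4k,
$$
we obtain $V^4\le C\sum_xf(x)^r\pi(x)^{-3r}$. Take expectations and use \eqref{eq:mtp}, which exchanges the two choices of $f$. As $4r\le5$,
$$
\E(V^\pm)^4\le C\,\E\big[\pi(o)^{-3r}V^\mp\big]\le C\|\pi(o)^{-3r}\|_{L^{4/3}}\|V^\mp\|_{L^4}\le C\|V^\mp\|_{L^4}.
$$
Both norms are finite, so the larger one is at most $C$.

Finally, by \eqref{eq:mtp} the two expectations in \eqref{eq:Gr} equal $\E[\pi(o)^rV^-]$ and $\E[\pi(o)^rV^+]$. They are bounded by H\"older's inequality, because $4r/3\le3/2$.
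\end{proof}

\subsection{Lower tails for sums over paths}
Let $\mathcal F$ be a family of paths, let $Z_\omega:=\sum_{\sigma\in\mathcal F}w_\omega(\sigma)$, and let $\omega,\omega'\in\Omega$ with $0<Z_{\omega'}<\infty$. Denote by $\ell(z)$ the mean number of visits to $z$ of a path chosen in $\mathcal F$ with probability $w_{\omega'}/Z_{\omega'}$. Condition (D) gives $|\log(\omega(z,s)/\omega'(z,s))|\le\epsilon/\kappa$, so by Jensen's inequality
\begin{equation}\label{eq:jensen}
\log\frac{Z_\omega}{Z_{\omega'}}\ge-\frac\epsilon\kappa\sum_{z\in\Delta(\omega,\omega')}\ell(z).
\end{equation}
We combine this with Corollary \ref{cor:tal} twice. The first application is to $\pi(o)$.

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:H}. For each $\eta\in(0,1)$ there are $c(\eta),C(\eta)>0$ such that
$$
\P\big(\pi(o)\le(1-\eta)e^{-t}\big)\le C(\eta)e^{-c(\eta)t^2/\epsilon^2}\qquad\text{for all }t>0 .
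$$
\end{lemma}

\begin{proof}
From $1=\E\pi(o)\le1-\eta+M^{2/3}\P(\pi(o)\ge1-\eta)^{1/3}$ we get $\P(\pi(o)\ge1-\eta)\ge\eta^3/M^2$. Take for $\mathcal F$ the paths ending at $o$, for which $\ell(z)=\pi(z)g(z,o)$. By \eqref{eq:Gr} and $\|\ell\|_2\le\|\ell\|_r$, there is $K=K(\eta,M)$ such that
$$
\cA:=\{1-\eta\le\pi(o)<\infty,\ \|\ell\|_2\le K\}
$$
has probability at least $\eta^3/(2M^2)$. If $\omega'\in\cA$ and $\pi_\omega(o)\le(1-\eta)e^{-t}$, then the sum in \eqref{eq:jensen} is at least $\kappa t/\epsilon$. Corollary \ref{cor:tal} gives the result.
\end{proof}

The second application shows that the killed walk has a fair chance of visiting any given set only a few times. Let $N_A$ be its total number of visits to $A\subseteq\Gamma$. By \eqref{eq:Gr} we can fix $K_0=K_0(M)\ge1$ with $\P(\|G(o,\cdot)\|_r\le K_0/2)\ge\frac12$. Define the stationary field
$$
Y(x):=\sup_A\ P^\theta_{x,\omega}\big(N_A\le K_0|A|^\delta\big)^{-1},
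$$
where $A$ ranges over the finite nonempty subsets of $\Gamma$.

\begin{lemma}\label{lem:Y}
If \eqref{eq:H} holds, then $\P(Y(o)>2e^t)\le Ce^{-ct^2}$ for all $t>0$. Furthermore, $\E U(o)^k\le C(k)$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Let $\omega'\in\cA:=\{\|G(o,\cdot)\|_r\le K_0/2\}$. By H\"older's inequality and $1-1/r\le\delta$, the mean of $N_A$ under $P^\theta_{o,\omega'}$ is at most $K_0|A|^\delta/2$. The event $\{N_A\le K_0|A|^\delta\}$ therefore has probability at least $\frac12$, and for the corresponding family of paths $\ell(z)\le2G_{\omega'}(o,z)$. The bound given by \eqref{eq:jensen} does not depend on $A$, so for all $\omega\in\Omega$
$$
Y_\omega(o)\le2\exp\Big\{\frac{2\epsilon}\kappa\sum_{z\in\Delta(\omega,\omega')}G_{\omega'}(o,z)\Big\}.
$$
As $\|G_{\omega'}(o,\cdot)\|_2\le K_0$ and $\epsilon\le1$, Corollary \ref{cor:tal} gives the tail estimate.

Under $P^\theta_{o,\omega}$, the variable $N_{\{o\}}$ is geometric with mean $U(o)$. Thus $1/Y(o)\le P^\theta_{o,\omega}(N_{\{o\}}\le K_0)\le K_0/U(o)$, which gives the moments of $U(o)$.
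\end{proof}

\subsection{Decay of the Green's function along the walk}
For $t\in(0,1]$ let $A_t:=\{y:g(o,y)>t\}$. Since $r\le2$, we have $|A_t|\le t^{-2}V^+$, and \eqref{eq:mtp} gives for every stationary field $\xi\ge0$
\begin{equation}\label{eq:level}
\E\sum_{y\in A_t}\xi(y)=\E\big[\xi(o)\,|\{x:g(x,o)>t\}|\big]\le t^{-2}\,\E[\xi(o)V^-].
\end{equation}

\begin{lemma}\label{lem:time}
Assume \eqref{eq:H}. For $n\ge1$ and $t:=n^{-48}$, the random variable $p_n:=\sum_{y\in A_t}Q^n(o,y)$ satisfies $\E p_n\le Cn^{-48}$.
\end{lemma}

\begin{proof}
Let $t':=n^{-144}$ and $A:=A_{t'}$. We split the paths contributing to $p_n$ according to whether they stay in $A$.

Let $H(z,y)$ be the total weight of the paths from $z$ to $y$ whose points after the first all lie in $A$. Decomposing at the last visit to $A^c$, the paths from $o$ to $y$ which do not stay in $A$ have total weight
$$
\sum_{z\notin A}G(o,z)H(z,y)\le t'\sum_{z\notin A}\pi(z)H(z,y)\le t'\pi(y).
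$$
The second inequality is the same decomposition applied to the paths defining $\pi(y)$. By \eqref{eq:level} and Lemma \ref{lem:V}, these paths contribute to $\E p_n$ at most $t't^{-2}\E[\pi(o)V^-]\le Cn^{-48}$.

For the remaining paths, we first discard the environments in which $V^+>n^{12}$ or $Y(y)>n^{1/4}$ for some $y\in A$. By Lemmas \ref{lem:V} and \ref{lem:Y} and by \eqref{eq:level}, their probability is at most
$$
Cn^{-48}+n^{288}\|V^-\|_{L^2}\,\P\big(Y(o)>n^{1/4}\big)^{1/2}\le Cn^{-48}.
$$
In the other environments $|A|\le n^{300}$, so that $|A|^\delta\le n^{1/4}$. Let $j:=\lceil K_0n^{1/4}\rceil$. By the definition of $Y$, from any point of $A$ the killed walk survives and stays in $A$ for $j$ more steps with probability at most $1-n^{-1/4}$. By the Markov property, it does so for $n$ steps with probability at most $(1-n^{-1/4})^{\lfloor n/j\rfloor}\le Ce^{-c\sqrt n}$.
\end{proof}

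\subsection{A higher moment of the density}
The following inequality rests on the independence of the environment and does not require \eqref{eq:H}.

\begin{lemma}\label{lem:entrance}
For all $\theta\in[\frac12,1)$,
$$
\E\pi(o)^{7/4}\le2\Big(\sum_{n\ge0}(n+1)^6I_n\Big)^{1/4},\qquad\text{where}\quad I_n:=\E\Big[\pi(o)\sum_yQ^n(o,y)G(o,y)^3\Big].
$$
\end{lemma}

\begin{proof}
For a finite set $A\ni o$ and $y\in A$, let $e_A(y)$ be $1-\theta$ times the total weight of the paths which end at $y$ and have all their earlier points outside $A$. This variable depends only on the environment outside $A$, and $\E e_A(y)\le\E\pi(y)=1$. Decomposing at the first entrance to $A$,
\begin{equation}\label{eq:entr}
\pi(o)=\sum_{y\in A}e_A(y)G(y,o).
\end{equation}

Consider the probability measure $\mu(d\omega,\sigma):=(1-\theta)w_\omega(\sigma)\P(d\omega)$ on pairs formed by an environment and a path ending at $o$. Its first marginal is $\pi(o)\P$. List the points of $\sigma$ backwards as $y_0=o,y_1,\dots,y_N$, let $A$ be the set of these points, and put
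$$
J:=\sum_{n\le N}(n+1)^{-2}e_A(y_n),\qquad T:=\max_{n\le N}\,(n+1)^2G(y_n,o).
$$
By \eqref{eq:entr}, $\pi(o)\le JT$. For a fixed path $\sigma$, the weight $w_\omega(\sigma)$ depends only on the environment in $A$, so it is independent of $e_A$ under $\P$. Hence $\int J\,d\mu\le\sum_n(n+1)^{-2}\le2$. Next, the paths with $N\ge n$ and $y_n=x$ have total weight $\pi(x)Q^n(x,o)/(1-\theta)$. Therefore, by \eqref{eq:mtp},
$$
\int T^3d\mu\le\sum_n(n+1)^6\,\E\sum_x\pi(x)Q^n(x,o)G(x,o)^3=\sum_n(n+1)^6I_n .
$$
Finally, $\E\pi(o)^{7/4}=\int\pi(o)^{3/4}d\mu\le(\int J\,d\mu)^{3/4}(\int T^3d\mu)^{1/4}$ by H\"older's inequality.
\end{proof}

\begin{cor}\label{cor:74}
If \eqref{eq:H} holds, then $\E\pi(o)^{7/4}\le C$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:Y} and H\"older's inequality, $I_0=\E[\pi(o)U(o)^3]$, $\E[\pi(o)^{5/4}U(o)^3]$ and $\E[\pi(o)U(o)^6]$ are all at most $C$. Fix $n\ge1$, let $t:=n^{-48}$, and consider the measure $\mu_n(d\omega,y):=\pi(o)Q^n(o,y)\P(d\omega)$. By \eqref{eq:mtp} and $\pi Q^n\le\pi$, every stationary field $\xi\ge0$ satisfies $\int\xi(y)\,d\mu_n\le\E[\pi(o)\xi(o)]$.

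If $y\notin A_t$, then $G(o,y)\le\min(U(y),t\pi(y))$, and since $U\ge1$ we get $G(o,y)^3\le t^{1/4}\pi(y)^{1/4}U(y)^3$. These points contribute at most $Cn^{-12}$ to $I_n$. By Cauchy--Schwarz, the points of $A_t$ contribute at most
$$
\E[\pi(o)U(o)^6]^{1/2}\,\E[\pi(o)p_n]^{1/2}\le C\|\pi(o)\|_{L^{3/2}}^{1/2}(\E p_n^3)^{1/6}\le Cn^{-8},
$$
where we used $p_n\le1$ and Lemma \ref{lem:time}. Thus $I_n\le Cn^{-8}$, and Lemma \ref{lem:entrance} concludes the proof.
\end{proof}

\subsection{Finishing the proof of Proposition \ref{prop:fast}}
The trivial bound $I_n\le\theta^n(1-\theta)^{-3}$ and Lemma \ref{lem:entrance} show that $\pi(o)\in L^{7/4}$ for each $\theta$, with a bound depending only on $\theta$. Moreover, $\pi(o)/(1-\theta)\ge1$ is a power series in $\theta$ with nonnegative coefficients. By dominated convergence $\Phi$ is continuous on $[\frac12,1)$, and we can fix an absolute constant $M>3$ with $\Phi(\frac12)<M$. We claim that, for $\epsilon$ small enough independently of $\theta$,
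\begin{equation}\label{eq:boot2}
\Phi(\theta)\le M\quad\Longrightarrow\quad\Phi(\theta)\le3 .
\end{equation}

Indeed, suppose that $\Phi(\theta)\le M$, fix $\eta\in(0,1)$, and let $L:=\log^+\big((1-\eta)/\pi(o)\big)$. By Lemma \ref{lem:lower}, $\E e^{5L}\to1$ and $\E L\to0$ as $\epsilon\to0$, uniformly in $\theta$ and $\P$. Since $\pi(o)\ge(1-\eta)e^{-L}$ and $\E\pi(o)=1$,
$$
\E\pi(o)^{-5}\le(1-\eta)^{-5}\,\E e^{5L},\qquad\E|\pi(o)-1|=2\,\E(1-\pi(o))^+\le2\eta+2\,\E L .
$$
By interpolation and Corollary \ref{cor:74},
$$
\|\pi(o)-1\|_{L^{3/2}}\le\|\pi(o)-1\|_{L^1}^{2/9}\,\|\pi(o)-1\|_{L^{7/4}}^{7/9}\le C(\eta+\E L)^{2/9},
$$
where $C$ does not depend on $\eta$. Taking first $\eta$ and then $\epsilon$ small proves \eqref{eq:boot2}. By continuity, \eqref{eq:H} holds for all $\theta\in[\frac12,1)$, and Lemma \ref{lem:Y} gives the bound on $\E U(o)$.\qed

\section{Proof of Theorems \ref{thm:trans} and \ref{thm:inv} (Part III): removing the killing}\label{sec:end}

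\subsection{Transience and the invariant measure}
Suppose that the simple random walk is transient. By G1 and G2, at least one of Propositions \ref{prop:poly} and \ref{prop:fast} applies. Making the dependence on $\theta$ explicit, we obtain $\epsilon_0>0$ such that under (D)$_{\kappa,\epsilon_0}$
$$
\sup_{\theta\in[1/2,1)}\E\big[U_\theta(o)+\pi_\theta(o)^{3/2}+\pi_\theta(o)^{-1}\big]\le C .
$$
As $\theta\uparrow1$, the variable $U_\theta(o)$ increases to $\sum_nP^n_\omega(o,o)$. Theorem \ref{thm:trans} follows by monotone convergence.

Along some sequence $\theta\uparrow1$, the variables $\pi_\theta(o)$ converge weakly in $L^{3/2}(\P)$ to a function $\varphi\ge0$ with $\E\varphi=1$. The last identity in \eqref{eq:basic} passes to the limit and gives
$$
\varphi(\omega)=\sum_{s\in S}\varphi(\tau_{s^{-1}}\omega)\,\omega(s^{-1},s).
$$
By translation invariance of $\P$, this says that $\mathbb Q:=\varphi\,\P$ is invariant for the environment seen from the walk. By Mazur's lemma, $\varphi$ is an almost sure limit of convex combinations of the $\pi_\theta(o)$. The functions $t^{3/2}$ and $t^{\pm q}$, $q\ge1$, are convex, so Fatou's lemma transfers the moment bounds of $\pi_\theta(o)$ to $\varphi$. This includes those of Proposition \ref{prop:poly} when the growth is polynomial, and Theorem \ref{thm:inv} is proved.\qed

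\subsection{Proof of Corollary \ref{cor:main}}
We follow the usual argument of Kozlov \cite{Ko85} for (i). Let $F$ be the indicator of an invariant set for the environment seen from the walk. By ellipticity and the equivalence of $\mathbb Q$ and $\P$, we have $F\circ\tau_s=F$ almost surely for all $s\in S$. Since $\Gamma$ is infinite and $\P$ is a product measure, $F$ is almost surely constant. Hence $\mathbb Q$ is ergodic, and uniqueness follows from the ergodic theorem.

When $\omega$ has law $\mathbb Q$, the increments $X_n^{-1}X_{n+1}$ thus form a stationary ergodic sequence. Kingman's theorem, applied to the subadditive array $|X_m^{-1}X_n|$, gives (ii) under $\mathbb Q$ and therefore under $\P$.

For (iii) we use the entropy method, as in \cite{KV83,BDKY15}. Let $H_n$ be the $\mathbb Q$-mean of the Shannon entropy of $P^n_\omega(o,\cdot)$, so that $H_n\le\log|B_n|=o(n)$. By the invariance of $\mathbb Q$,
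$$
H_{n+1}-H_n=\int\sum_{s\in S}\omega(o,s)\,\mathrm{KL}\big(P_\omega^n(s,\cdot)\,\big|\,P_\omega^{n+1}(o,\cdot)\big)\,\mathbb Q(d\omega),
$$
where $\mathrm{KL}$ denotes relative entropy. These nonnegative increments have lower limit $0$. By Pinsker's inequality, along a subsequence the total variation distance between $P^n_\omega(s,\cdot)$ and $P^{n+1}_\omega(o,\cdot)$ tends to $0$ almost surely, for each $s\in S$. So almost surely every bounded harmonic function takes the same value at $o$ and at its neighbors. By translation invariance the same holds at every site, and the function is constant.\qed

\end{document}
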